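\documentclass{amsart}
\usepackage{amssymb,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\bA}{\mathbb A}
\newcommand{\bC}{\mathbb C}
\newcommand{\bF}{\mathbb F}
\newcommand{\bN}{\mathbb N}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\Gm}{\mathbb G_{\mathrm m}}
\newcommand{\Ql}{\overline{\mathbb Q}_\ell}
\newcommand{\cA}{\mathcal A}
\newcommand{\cO}{\mathcal O}
\newcommand{\cT}{\mathcal T}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fb}{\mathfrak b}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
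\newcommand{\ga}{\gamma}
\newcommand{\Ga}{\Gamma}
\newcommand{\oh}{\frac12}
\newcommand{\gm}{\mathbf g}
\newcommand{\one}{\mathbf 1}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ang}[1]{\langle #1\rangle}
\newcommand{\nn}[1]{\lVert #1\rVert}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Exp}{Exp}
\DeclareMathOperator{\Nil}{Nil}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}
\title[Quiver invariants on arbitrary walls]{Quiver invariants on arbitrary walls and the semistable Kac conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Mozgovoy and Reineke expressed rank two wall-crossing through abelian quiver invariants, and proved that these invariants are positive and geometric on rays where the Euler form is symmetric. We extend their wall-crossing theorem to any rank and any two stability functions, and positivity and geometricity to every ray. The extension requires a quadratic twist, and our condition on the twist is sharp. For arbitrary dimension vectors we prove their generalization of the Kac conjecture: absolutely indecomposable semistable representations are counted by a polynomial with nonnegative coefficients. We also prove their conjecture on the semistable Tutte polynomial.
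\end{abstract}

\maketitle

\section{Introduction}
Manschot, Pioline and Sen \cite{MPS} described the jump of BPS invariants across a wall of marginal stability by a sum over multi-centered bound states. Mozgovoy and Reineke \cite{MR} proved that a version of this MPS formula, with abelian quiver invariants as coefficients, is equivalent to the Kontsevich--Soibelman (KS) formula \cite{KS1} in a lattice of rank two (for the original version see \cite{Sen}). They showed that abelian invariants are positive and geometric under a symmetry assumption, and they proposed two further positivity conjectures. In this paper we remove the restriction on the rank and the symmetry assumption, and we prove both conjectures.

We begin by recalling the invariants (see Section \ref{sec:prelim} for notation). Let $Q$ be a quiver with a stability function $Z$, and put $\gm=q^{\oh}-q^{-\oh}$. The quiver $Q(\al)$ is obtained by replacing each vertex $i$ by $\al_i$ copies. Its representations of dimension $\one=(1,\dots,1)$ are called abelian, and $f_Z(\al)$ is the virtual motive of the stack of semistable ones. For a ray $l\subset\bC$ put
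\[
F_{Z,l}=1+\sum_{Z(\al)\in l}f_Z(\al)\frac{x^\al}{\al!},\qquad
\Lambda_l=\{\al\mid Z(\al)\in l,\ f_Z(\al)\ne0\}.
\]
The abelian invariants of \cite{MR} are the coefficients of $x^\al/\al!$ in $\gm\log F_{Z,l}$. The symmetry assumption says that the skew form $\ang{-,-}$ of $Q$ vanishes on $\Lambda_l$. Without it these coefficients can be negative, whether the logarithm is taken in the quantum torus or in the commutative power series ring (Example \ref{ex:naive}).

We call an integral bilinear form $p$ on the lattice of dimension vectors a \emph{polarization} of $l$ if
\[
p(\be,\ga)-p(\ga,\be)=\ang{\be,\ga}\qquad\text{for all }\be,\ga\in\Lambda_l,
\]
and we call it \emph{nonnegative} if $p(\be,\ga)\ge0$ for all $\be,\ga\in\Lambda_l$. With $T_p(x^\al)=q^{\oh p(\al,\al)}x^\al$, define the polarized abelian invariants by the identity of commutative power series
\begin{equation}\label{eq:g}
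T_pF_{Z,l}=\exp\bigg(\frac1\gm\sum_{Z(\al)\in l}g^p_Z(\al)\frac{x^\al}{\al!}\bigg).
\end{equation}
The assumption of \cite{MR} holds exactly when $p=0$ is a polarization, and then $g^0_Z$ is their invariant. Every ray has a nonnegative polarization, namely the adjacency form of the opposite quiver $Q^\op$. The following result contains \cite[Theorem 1.1]{MR}.

\begin{theorem}\label{th:wc}
In a lattice of any rank, and for any two stability functions, generic or not, the KS formula \eqref{eq:KS} is equivalent to the MPS formula \eqref{eq:MPS}. The coefficients of the latter are polarized abelian invariants of a quiver with integer arrow multiplicities. They are the Laurent polynomials given by \eqref{eq:trees} and \eqref{eq:formula}.
\end{theorem}

Joyce \cite{Joy} solved the wall-crossing recursion for two arbitrary stabilities by an alternating sum over ordered decompositions. Tree formulas are known for numerical invariants \cite{JS} and for the expansion in attractor invariants \cite{AB,Moz2}. Theorem \ref{th:wc} identifies the coefficients with abelian invariants, by an extension of the argument of \cite{MR}.

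Let $\Omega^p_Z(\al)$ be the motivic Donaldson--Thomas (DT) invariants twisted in the same way; see \eqref{eq:DT}. The next two theorems contain \cite[Theorems 1.3 and 1.4]{MR} as the case $p=0$.

\begin{theorem}\label{th:pos}
For every quiver, every stability function, every ray and every nonnegative polarization $p$, the invariants $g^p_Z(\al)$ and $\Omega^p_Z(\al)$ lie in $\bN[q^{\pm\oh}]$.
\end{theorem}

\begin{theorem}\label{th:geom}
If the polarization $p$ is the adjacency form of a quiver $P$, then $g^p_Z(\al)=[X]_\vir$ for a smooth variety $X$ with pure cohomology. This variety is open in a moduli space of stable abelian representations of $(Q\cup P)(\al)$.
\end{theorem}

For rays with symmetric Euler form, positivity of DT invariants is due to Efimov \cite{Ef} and to Meinhardt and Reineke \cite{MeR}; we use their theorem for the statement on $\Omega^p_Z$. The small resolutions of \cite{Re2}, which generalize the moduli spaces of \cite{MR}, also require this symmetry. Our hypothesis on $p$ is optimal in the following sense.

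\begin{theorem}\label{th:sharp}
Let $a,b\in\bN$ and $c,c'\in\bZ$ satisfy $a+c=b+c'$. Given an oriented simple graph, replace each edge $i\to j$ by $a$ arrows from $i$ to $j$ and $b$ arrows from $j$ to $i$, and put $p(i,j)=c$ and $p(j,i)=c'$. Let the other entries of $p$ be zero, so that $p$ polarizes every ray. Then $g^p_Z(\al)\in\bN[q^{\pm\oh}]$ for all graphs, all $Z$ and all $\al$ if and only if $c,c'\ge0$.
\end{theorem}

Let $a_Z(Q,\al)(q)$ be the number of isomorphism classes of absolutely indecomposable $Z$-semistable representations of dimension $\al$ over $\bF_q$. For $P=Q^\op$, decomposing abelian representations into indecomposables gives $g^p_Z(\al)=q^{\oh(|\al|-1)}a_Z(Q(\al),\one)$; compare \cite[Theorem 7.8]{MR}. Our main application extends positivity and geometricity of these counts to all dimension vectors. It proves \cite[Conjecture 7.16]{MR}.

\begin{theorem}\label{th:kac}
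For all $Q$, $Z$ and $\al\ne0$ we have $a_Z(Q,\al)\in\bN[q]$. More precisely,
\[
a_Z(Q,\al)=\sum_j\dim H^{2j}_c(Y_\xi,\Ql)_{\sgn}\,q^{j-d},
\]
where $Y_\xi$ is the smooth variety of dimension $2d$ defined in Section \ref{sec:kacproof}, and the subscript denotes the sign component for an action of $\prod_iS_{\al_i}$. If all $Z$-semistable representations of dimension $\al$ are semistable for another stability function $Z_0$, then $a_{Z_0}(Q,\al)-a_Z(Q,\al)\in\bN[q]$. In particular, $a_Z(Q,\al)$ is bounded coefficientwise by the Kac polynomial.
\end{theorem}

For trivial stability this is the Kac conjecture, proved by Crawley-Boevey and Van den Bergh \cite{CBV} for indivisible $\al$, by Mozgovoy \cite{Moz1} for quivers with a loop at each vertex, and by Hausel, Letellier and Rodriguez-Villegas \cite{HLRV} in general. Davison \cite{Dav} proved variants with nilpotency conditions. For general $Z$, Hua \cite{Hua} proved that $a_Z(Q,\al)\in\bQ[q]$. We follow the strategy of \cite{HLRV} and add two ingredients. One is a contracting $\Gm$-action on open sets defined by semistability on a subquiver, which also underlies Theorem \ref{th:geom}. The other is a form of their point count that holds for one representation at a time.

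Finally, \cite[Conjecture 7.17]{MR} has an elementary proof.

\begin{theorem}\label{th:tutte}
The semistable Tutte polynomial of $(Q,Z)$ is a sum of ordinary Tutte polynomials of minors of $Q$. Hence it lies in $\bN[t,q]$.
\end{theorem}

Section \ref{sec:prelim} fixes notation. In Section \ref{sec:comb} we use flows of minimal cost to prove Theorem \ref{th:tutte} and a formula in terms of spanning trees. Positivity and its sharpness are proved in Section \ref{sec:pos}, and geometricity in Section \ref{sec:geom}. Section \ref{sec:kac} treats indecomposable representations, and Section \ref{sec:wc} the wall-crossing formula.

\section{Notation and preliminaries}\label{sec:prelim}

\subsection{Quivers and stability functions}
Quivers are finite, except in Section \ref{sec:wc}. The adjacency form $r$ of $Q$ is the bilinear form on $\bZ^{Q_0}$ for which $r(i,j)$ is the number of arrows from $i$ to $j$. Put
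\[
\chi(\al,\be)=\al\cdot\be-r(\al,\be),\qquad \ang{\al,\be}=r(\be,\al)-r(\al,\be),
\]
and $|\al|=\sum\al_i$, $\al!=\prod\al_i!$. The quantum torus has the product $x^\al\circ x^\be=q^{\oh\ang{\al,\be}}x^{\al+\be}$. Motives lie in the Grothendieck ring of complex varieties with scalars extended to $\bQ(q^{\oh})$, where $q=[\bA^1]$. For smooth $X$ we write $[X]_\vir=q^{-\oh\dim X}[X]$.

A stability function is a linear map $Z\colon\bZ^{Q_0}\to\bC$ such that every $Z(i)$ is nonzero with argument in $(0,\pi]$. The phase of a dimension vector $\al\ne0$ is $\arg Z(\al)$, and $<_Z$ compares phases. A representation is semistable if no subrepresentation has larger phase. The group $\GL_\al$ acts on the representation space $R(Q,\al)$ and on its semistable locus $R_Z(Q,\al)$. The symbol $\prod^\curvearrowright$ denotes the $\circ$-product in order of decreasing phase.

For a ray $l$, let $\cA_l$ consist of $0$ and the semistable representations with $Z$-value in $l$. This category is closed under kernels, cokernels and extensions. Choose $z\in l$ and put $\theta(\be)=\operatorname{Im}(Z(\be)/z)$. Then $M\in\cA_l$ if and only if $M$ is $\theta$-semistable, meaning that $\theta(M)=0$ and $\theta(N)\le0$ for all $N\subset M$. In bounded dimension we may replace $\theta$ by an integral form with the same signs, so King's moduli spaces $M_\theta(Q,\al)$ are available \cite{King}.

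Suppose that $\be<_Z\ga$ implies $\be<_{Z'}\ga$ for all $\be,\ga\le\dim M$. Then the Harder--Narasimhan (HN) factors of $M$ for $Z'$ are $Z$-semistable, and their $Z$-phases decrease weakly. Grouping them gives the HN filtration for $Z$. Hence
\begin{equation}\label{eq:refine}
M\in\cA_l\iff\text{all HN factors of $M$ for $Z'$ have $Z$-value in $l$.}
\end{equation}

\subsection{Abelian invariants}
A \emph{signed quiver} is a set $Q_0$ with a function $r\colon Q_0\times Q_0\to\bZ$. The signed quiver $Q(\al)$ has vertex set $S=\{i_k\mid 1\le k\le\al_i\}$ and $r(i_k,j_{k'})=r(i,j)$. We evaluate $r$, $p$ and $Z$ on a subset $I\subset S$ through its image $\sum_{i_k\in I}i\in\bZ^{Q_0}$.

A quiver is called semistable if its abelian representation with all arrows equal to $1$ is semistable. View each subset $G\subset I\times I$ as a quiver on $I$, and put
\begin{equation}\label{eq:f}
f_Z(I)=\gm^{-|I|}q^{-\oh r(I,I)}\sum_{G\text{ semistable}}\ \prod_{e\in G}(q^{r(e)}-1),\qquad f_Z(\al)=f_Z(S).
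\end{equation}
For an ordinary quiver this equals $[R_Z(Q(\al),\one)]_\vir/[\Gm^S]_\vir$, since semistability depends only on which arrows are nonzero. For a signed quiver, let $\Lambda_l$ consist of the $\al$ with $Z(\al)\in l$ for which the sum has a nonzero term. This agrees with the earlier definition for ordinary quivers. Polarizations and $g^p_Z$ are defined as before. Equation \eqref{eq:g} says that, whenever $Z(J)\in l$,
\begin{equation}\label{eq:cumulant}
q^{\oh p(J,J)}f_Z(J)=\sum_{\{J_1,\dots,J_n\}}\ \prod_{k}\frac{g^p_Z(J_k)}{\gm}.
\end{equation}
The sum is over set partitions of $J$ with all $Z(J_k)\in l$. These equations determine $g^p_Z$ recursively.

A \emph{deformation} of $Z$ is a stability function $Z'$ on $Q(\al)$ such that distinct nonempty subsets of $S$ have distinct phases and $I<_ZJ$ implies $I<_{Z'}J$. A general small perturbation of $Z$ is a deformation. Let $\Pi(J)$ be the set of partitions of $J$ into blocks with $Z(I_k)\in l$. We always number the blocks so that $I_1>_{Z'}\dots>_{Z'}I_s$.

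\begin{lemma}[{cf.\ \cite[Theorem 3.3, Proposition 6.3]{MR}}]\label{lm:HN}
For a signed quiver, the product $\prod_l^\curvearrowright F_{Z,l}$ does not depend on $Z$. If $Z'$ is a deformation of $Z$ and $Z(J)\in l$, then
\[
f_Z(J)=\sum_{(I_1,\dots,I_s)\in\Pi(J)}q^{\oh\sum_{j<k}\ang{I_j,I_k}}\prod_kf_{Z'}(I_k).
\]
\end{lemma}
\begin{proof}
The HN filtration assigns to each $G\subset J\times J$ the unique ordered partition $(I_1,\dots,I_s)$ with decreasing phases such that each $G|_{I_k}$ is semistable and no arrow goes from $I_j$ to $I_k$ for $j<k$. The arrows from $I_k$ to $I_j$ are unrestricted and contribute $q^{r(I_k,I_j)}$. With the weights of \eqref{eq:f}, the quivers of a given type therefore have total weight $q^{\oh\sum_{j<k}\ang{I_j,I_k}}\prod_kf_Z(I_k)$. For $J=S$, the sum over all types is the coefficient of $x^\al/\al!$ in the product. It equals $\gm^{-|\al|}q^{\oh r(\al,\al)}$, which proves the first claim. For the second, apply the same computation to $Z'$ and use \eqref{eq:refine}.
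\end{proof}

\subsection{Circle compact actions}
A $\Gm$-action is \emph{circle compact} if its fixed locus is proper and $\lim_{t\to0}tx$ exists for every point $x$. If the target of a proper equivariant morphism is circle compact, then so is the source. A smooth quasi-projective variety with a circle compact action has pure cohomology. For these facts see \cite[Propositions 2.2 and 2.3]{MR}. We need a version for families, close to Nakajima's appendix to \cite{CBV}.

\begin{proposition}\label{pr:family}
Let $\cX$ be a smooth quasi-projective variety over a finite field, with a circle compact action. Let $\lambda\colon\cX\to\bA^m$ be a smooth morphism with $\lambda(tx)=t^e\lambda(x)$ for some $e>0$. Then $R^i\lambda_!\Ql$ is geometrically constant and pure of weight $i$.
\end{proposition}
\begin{proof}
We may enlarge the finite field. The components $F$ of the fixed locus are smooth and projective. Since $\cX$ is quasi-projective, their attracting sets $\cX_F$ are the successive differences of a filtration of $\cX$ by closed subsets. By \cite{BB}, locally over $F$ the set $\cX_F$ is a product with a representation $V$ of $\Gm$ having positive weights.

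At a point of $F$, the differentials of $\lambda_1,\dots,\lambda_m$ are independent and vanish on tangent vectors of weight other than $e$. So they are independent on $V$. By the graded Nakayama lemma, the $\lambda_j$ are locally over $F$ part of a homogeneous coordinate system on the fibres. Thus $\cX_F\to F\times\bA^m$ is a locally trivial bundle of affine spaces, of rank $n$ say. The $i$-th direct image with compact support from $\cX_F$ is therefore geometrically constant with stalk $H^{i-2n}(F)(-n)$, which is pure of weight $i$.

The connecting maps of the filtration vanish by weights. So $R^i\lambda_!\Ql$ is lisse, pure of weight $i$, and an iterated extension of geometrically constant sheaves. A pure lisse sheaf on a normal variety is geometrically semisimple \cite[3.4.1(iii)]{Del}, and the claim follows.
\end{proof}

\section{Flows and the semistable Tutte polynomial}\label{sec:comb}
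We identify a spanning subquiver $G\subset Q$ with its set of arrows. Let $\kappa(G)$ be its number of connected components and $n(G)=|G|-|Q_0|+\kappa(G)$. The semistable Tutte polynomial is
\[
\cT_Z(Q;t,q)=\sum_{G\text{ semistable}}(t-1)^{\kappa(G)-\kappa(Q)}(q-1)^{n(G)}.
\]
The same sum over all $G$ is the Tutte polynomial $\cT(Q;t,q)$, which lies in $\bN[t,q]$ \cite[Chapter X]{Bol}. Call an interval $[A,B]=\{G\mid A\subset G\subset B\}$ \emph{good} if $A$ is a forest and $\kappa(B)=\kappa(Q)$. The sum over a good interval is $\cT(B/A;t,q)$. We will partition the semistable subquivers into good intervals.

Given costs $c_a\in\bR$ on the arrows, the cost of $\phi\in\bR^{Q_1}$ is $\sum c_a\phi_a$. A circulation is a vector $\phi$ whose outflow equals its inflow at every vertex. The search in the next proof is modelled on the interval partitions of Gessel and Sagan \cite{GS}.

\begin{lemma}\label{lm:intervals}
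Let $D$ be a quiver with costs such that every nonzero integral circulation has nonzero cost. Then the spanning subquivers without oriented cycles of negative cost form a disjoint union of good intervals.
\end{lemma}
\begin{proof}
Arrows between different strongly connected components lie on no oriented cycle. We can therefore take products of good intervals for the components and add those arrows to all upper ends. So assume that $D$ is strongly connected. For each $U\subsetneq D_0$ fix a vertex $v(U)\notin U$, chosen to be the source of an arrow into $U$ if $U\ne\varnothing$.

Let $G$ have no negative oriented cycle. Put $U_0=\varnothing$ and $v_k=v(U_{k-1})$. Let $V_k$ be the set of vertices reached from $v_k$ by oriented paths in $G$ that avoid $U_{k-1}$, and put $U_k=U_{k-1}\cup V_k$. Continue until $U_k=D_0$. For $u\in V_k$ there is a cheapest such path from $v_k$ to $u$, of cost $\delta(u)$ say. It is unique by the assumption on costs. These paths form a spanning tree of $V_k$, and we let $A$ be the union of these trees.

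Let $B$ consist of all arrows of $D$ from some $V_k$ to $U_{k-1}$, and all arrows $a\colon u\to u'$ inside some $V_k$ with $\delta(u)+c_a\ge\delta(u')$. Then $A\subset G\subset B$, and $B$ is connected by the choice of the $v_k$. An oriented cycle in $B$ stays in one $V_k$ and has nonnegative cost. Every member of $[A,B]$ produces the same sets $V_k$ and the same cheapest paths, hence the same interval. So these intervals form the required partition.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:tutte}]
Let $\theta$ correspond to the ray of $Z(\one)$. A \emph{flow} is a vector $\phi\in\bR_{\ge0}^{Q_1}$ whose outflow minus inflow at each vertex $i$ is $\theta(i)$. By Gale's theorem \cite{Gale}, $G$ supports a flow if and only if $\theta(I)\le0$ for every set $I$ that no arrow of $G$ leaves. This is the condition that $G$ is semistable. (For flows and toric quiver moduli see \cite{AH}.)

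Choose positive costs that are linearly independent over $\bQ$. Let $\phi$ be a flow on $G$. A \emph{residual cycle} is a cycle of the underlying graph of $G$, traversed so that all arrows used backwards lie in the support of $\phi$. Its cost is nonzero. A small multiple of it can be added to $\phi$, and every other flow on $G$ differs from $\phi$ by a positive combination of residual cycles. Hence each semistable $G$ has a unique cheapest flow, characterized by having no residual cycle of negative cost. The support of this flow is a forest, because a cycle in the support is residual in both directions.

Fix a flow $\phi$ whose support $\Phi$ is a forest. Adding a term $\pi(j)-\pi(i)$ to the cost of every arrow $i\to j$ does not change the cost of any circulation. Choose $\pi$ so that the new costs vanish on $\Phi$. They define costs on $D=Q/\Phi$, and every integral circulation of $D$ lifts to one of $Q$ with the same cost. Residual cycles contract to closed oriented walks, and oriented cycles lift to residual cycles. Thus $\phi$ is the cheapest flow of $G$ if and only if $G\supset\Phi$ and $G/\Phi$ has no negative oriented cycle. By Lemma \ref{lm:intervals}, these $G$ form a disjoint union of good intervals $[\Phi\cup A,\Phi\cup B]$. Summing over $\phi$ proves the theorem.
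\end{proof}

Now let $Q$ be a signed quiver, $I\subset Q(\al)_0$, and $Z'$ a deformation. Choose costs as above on $I\times I$. For a spanning tree $\tau\subset I\times I$ and $e\notin\tau$, let $\epsilon_\tau(e)=\pm1$ be the sign of the cost of the cycle in $\tau\cup\{e\}$, traversed in the direction of $e$. Put $[n]_q=(q^{n/2}-q^{-n/2})/\gm$.

\begin{corollary}
We have
\begin{equation}\label{eq:trees}
\gm f_{Z'}(I)=\sum_\tau\ \prod_{e\in\tau}[r(e)]_q\prod_{e\notin\tau}q^{\oh\epsilon_\tau(e)r(e)},
\end{equation}
where $\tau$ runs over the $Z'$-semistable spanning trees in $I\times I$.
\end{corollary}
\begin{proof}
Apply the preceding proof to the quiver $I\times I$. All its semistable subquivers are connected, so the supports $\Phi$ are the semistable spanning trees $\tau$. The quiver $D$ has one vertex, and we get the single interval $[\tau,\tau\cup\epsilon_\tau^{-1}(1)]$. Now sum \eqref{eq:f} over these intervals.
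\end{proof}

At $q=1$ this is a count of stable spanning trees, as in \cite{RSW}. A related decomposition of toric Nakajima varieties appears in \cite{AMR}.

\section{Positivity on an arbitrary ray}\label{sec:pos}

\subsection{Abelian invariants}
For $(I_1,\dots,I_s)\in\Pi(J)$ put
\[
C(I_1,\dots,I_s)=(q-1)^{1-s}\sum_H\ \prod_{\{j<k\}\in H}\big(q^{p(I_j,I_k)}-1\big),
\]
where $H$ runs over the connected simple graphs on $\{1,\dots,s\}$. Each $H$ has at least $s-1$ edges, so $C\in\bZ[q^{\pm1}]$.

\begin{proposition}\label{pr:formula}
For a signed quiver, a polarization $p$ and a deformation $Z'$,
\begin{equation}\label{eq:formula}
g^p_Z(J)=\sum_{(I_1,\dots,I_s)\in\Pi(J)}q^{\oh(s-1)}\,C(I_1,\dots,I_s)\prod_kq^{\oh p(I_k,I_k)}\gm f_{Z'}(I_k).
\end{equation}
Hence $g^p_Z(\al)\in\bZ[q^{\pm\oh}]$. For an ordinary quiver and nonnegative $p$ we have $g^p_Z(\al)\in\bN[q^{\pm\oh}]$.
\end{proposition}
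\begin{proof}
A $Z'$-semistable quiver is $Z$-semistable, so only blocks in $\Lambda_l$ contribute in Lemma \ref{lm:HN}. For such blocks $\ang{I_j,I_k}+p(I_j,I_k)+p(I_k,I_j)=2p(I_j,I_k)$. Therefore
\[
q^{\oh p(J,J)}f_Z(J)=\sum_{\Pi(J)}\ \prod_{j<k}q^{p(I_j,I_k)}\prod_kq^{\oh p(I_k,I_k)}f_{Z'}(I_k).
\]
Write each factor $q^{p(I_j,I_k)}$ as $1+(q^{p(I_j,I_k)}-1)$, expand into a sum over graphs on the set of blocks, and split each graph into connected components. The order of two blocks does not depend on the other blocks. So the right side of \eqref{eq:formula} satisfies the recursion \eqref{eq:cumulant}, which proves the formula.

If all $p(I_j,I_k)\ge0$, let $\Delta$ be the graph with $p(I_j,I_k)$ edges between $j<k$. Then $C$ equals $\cT(\Delta;1,q)$ if $\Delta$ is connected, and $0$ otherwise. The remaining claims follow from \eqref{eq:trees}.
\end{proof}

\subsection{Donaldson--Thomas invariants}
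Let $\Exp(f)=\exp(\sum_{n\ge1}\psi_n(f)/n)$, where the ring homomorphism $\psi_n$ sends $x^\al$ to $x^{n\al}$ and $-q^{\oh}$ to $(-q^{\oh})^n$. Define
\begin{equation}\label{eq:DT}
A_{Z,l}=1+\sum_{Z(\al)\in l}\frac{[R_Z(Q,\al)]_\vir}{[\GL_\al]_\vir}x^\al,\qquad
T_pA_{Z,l}=\Exp\bigg(\frac1\gm\sum_\al\Omega^p_Z(\al)x^\al\bigg).
\end{equation}
We use the following known result. If the skew form vanishes on all dimension vectors of the ray, then $\Omega^0_Z(\al)\in\bN[q^{\pm\oh}]$, and $\Omega^0_Z(\al)=0$ unless there is a stable representation of dimension $\al$. Indeed, $\Omega^0_Z(\al)$ is then the normalized Poincar\'e polynomial of the compactly supported intersection cohomology of the closure of the stable locus; see \cite[Theorem 1.1]{MeR} and \cite[Theorem 2.3]{Re2}. Positivity for trivial stability is Efimov's theorem \cite{Ef}. Auxiliary quivers like the one below are also used in \cite{KS2,Moz1,DM}.

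\begin{proof}[Proof of Theorem \ref{th:pos}]
By Proposition \ref{pr:formula} it remains to treat $\Omega^p_Z(\al)$. We work modulo the monomials $x^\be$ with $\be\not\le\al$. Let $Z'$ be a very general small perturbation of $Z$ on $Q$, so that only proportional vectors have equal phase. By \eqref{eq:refine} and the HN recursion \cite{Re1}, $A_{Z,l}$ is the ordered product of the series $A_{Z',l'}$ over the rays $l'=\bR_{>0}Z'(\be)$ with $\be\le\al$ and $Z(\be)\in l$. By the result just quoted, it is thus a finite $\circ$-product of factors
\[
\Exp(q^{k_u/2}x^{\be_u}/\gm),\qquad k_u\in\bZ,\quad u=1,\dots,s,
\]
where each $\be_u$ is the dimension of an object of $\cA_l$. A choice of bases turns this object into a semistable abelian representation of $Q(\be_u)$, so $\be_u\in\Lambda_l$.

Write $k_u=2j_u+e_u$ with $e_u\in\{0,1\}$, and put $y_u=q^{j_u}x^{\be_u}$. By Euler's identities, the $u$-th factor is $\sum_{n\ge0}q^{e_un^2/2}y_u^n/[\GL_n]_\vir$. On the span of $\Lambda_l$ we have $T_p(x^\be\circ x^\ga)=q^{p(\be,\ga)}T_p(x^\be)T_p(x^\ga)$. Consequently
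\[
T_pA_{Z,l}=\sum_{n\in\bN^s}\frac{q^{\oh\sum_{u,v}b_{uv}n_un_v}}{[\GL_n]_\vir}\,y^n,
\]
where $b_{uu}=p(\be_u,\be_u)+e_u$ and $b_{uv}=b_{vu}=p(\be_u,\be_v)$ for $u<v$. All $b_{uv}$ are nonnegative, so this is the series of a symmetric quiver with trivial stability. By Efimov's theorem it equals $\Exp(\gm^{-1}\sum_nc_ny^n)$ with $c_n\in\bN[q^{\pm\oh}]$. The substitution $y_u=q^{j_u}x^{\be_u}$ commutes with $\Exp$, and the theorem follows.
\end{proof}

\subsection{Sharpness}
\begin{proof}[Proof of Theorem \ref{th:sharp}]
Sufficiency follows from Theorem \ref{th:pos}. For necessity we may assume $c<0$, after reversing the orientation of the graph if needed. Put $u=q^{a+c}-1$ and $v=q^{a+c}-q^c$. For a single edge and trivial stability, $g^p_Z(\one)=u/\gm$. This is negative at $q=2$ if $a+c<0$, so assume $a+c\ge0$.

Take a cycle with $2N\ge4$ vertices, with each edge oriented from its odd end to its even end. Choose $Z$ so that $\theta$ is $1$ on odd vertices and $-1$ on even ones. For a set $J$ with $\theta(J)=0$ that spans $e(J)$ edges, put
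\[
F(J)=\gm^{|J|}q^{\oh p(J,J)}f_Z(J)=q^{(c-b)e(J)}[R_Z(Q|_J,\one)],\qquad K(J)=\gm^{|J|-1}g^p_Z(J).
\]
By \eqref{eq:cumulant}, $F(J)$ is the sum of $\prod_kK(J_k)$ over partitions into blocks with $\theta(J_k)=0$. An unrestricted edge contributes $1+u$ to $F(J)$. An edge on which some forward arrow must be nonzero contributes $v$.

A proper subset $J$ is a union of paths. It supports no flow if one of them has an odd number of vertices. On a path with $2k$ vertices, the net flow must be $1$ on the perfect matching and $0$ elsewhere, so this path contributes $v^k(1+u)^{k-1}$. It follows that $K=v^ku^{k-1}$ on such a path, and $K=0$ on all other proper subsets.

On the whole cycle, the net flows along the two perfect matchings are $\phi$ and $1-\phi$ for some $\phi\in\bR$. If some value of $\phi$ is possible, then $0$ or $1$ is possible. So a representation is semistable exactly when one of the matchings has a nonzero forward arrow on each edge, and $F(Q_0)=2v^N(1+u)^N-v^{2N}$. Partitions into at least two paths contribute $2v^N\sum_{j\ge2}\binom Nju^{N-j}$. Hence
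\begin{equation}\label{eq:cycle}
\gm^{2N-1}g^p_Z(\one)=v^N\big(2u^{N-1}(u+N)-v^N\big).
\end{equation}
At $q=2$ we have $0\le u<v$, so this is negative for large $N$.
\end{proof}

\begin{example}\label{ex:naive}
Take $(a,b,c,c')=(2,0,-1,1)$. Then $T_p$ is the identity, so $g^p_Z$ comes from the commutative logarithm of $F_{Z,l}$ itself. For $N=6$ and $t=q^{-1}$, formula \eqref{eq:cycle} gives
\[
g^p_Z(\one)=q^{13/2}\big(2(1+5t)(1+t)^6-(1-t)(1+t)^{12}\big).
\]
The coefficient of $q^{5/2}$ is $-45$.

For the logarithm in the quantum torus, take the arrows $i\to0$ for $i=1,\dots,4$, with trivial stability. Then $F_{Z,l}=\exp(x_0/\gm)\circ\exp((x_1+\dots+x_4)/\gm)$. By the Baker--Campbell--Hausdorff formula, the coefficient of $x^\one$ in $\gm\log F_{Z,l}$ is the Bernoulli number $B_4=-1/30$.
\end{example}

\section{Geometricity of polarized invariants}\label{sec:geom}
Let $Q$ be a subquiver of $\tilde Q$, and let $\tilde\al$ be a dimension vector of $\tilde Q$ with some coordinate equal to $1$. Write $\al$ for its restriction to $Q$. Let $\theta(\al)=0$, and extend $\theta$ by zero to $\tilde Q$. Choose $\theta'$ with $\theta'(\tilde\al)=0$ such that, for $0<\be<\tilde\al$, the number $\theta'(\be)$ is nonzero and has the sign of $\theta(\be)$ whenever $\theta(\be)\ne0$. Then $M_{\theta'}(\tilde Q,\tilde\al)$ is smooth and quasi-projective. Let
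\[
X\subset M_{\theta'}(\tilde Q,\tilde\al)
\]
be the open set of representations whose restriction to $Q$ is $\theta$-semistable. The following lemma holds in any characteristic.

\begin{lemma}\label{lm:contract}
Let $\Gm$ act with weight $1$ on the arrows of $Q$ and with weight $N$ on the other arrows. For large $N$ the action on $X$ is circle compact.
\end{lemma}
\begin{proof}
The space $M=M_\theta(Q,\al)$ is projective over the cone $R(Q,\al)/\!\!/\GL_\al$, so it is circle compact. It is the Proj of a ring of semi-invariants. Cover it by finitely many affine sets $M_s=\{s\ne0\}$, where each semi-invariant $s$ is homogeneous for the $\Gm$-action.

Each $s$ is also a semi-invariant of $\tilde Q$, and defines an affine open set $Y_s\subset M_\theta(\tilde Q,\tilde\al)$. Put $Y=\bigcup Y_s$. By King's criterion, $X$ is the preimage of $Y$ under the projective equivariant morphism $M_{\theta'}(\tilde Q,\tilde\al)\to M_\theta(\tilde Q,\tilde\al)$. So it suffices to treat $Y$.

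Restriction to $Q$ gives an equivariant morphism $\pi\colon Y\to M$ with $\pi^{-1}(M_s)=Y_s$. Grade $\cO(Y_s)$ by $\bZ\times\bN$, using the degree in the arrows of $Q$ and the degree in the other arrows. The part of second degree zero is $\cO(M_s)$. Over this part, $\cO(Y_s)$ is generated by finitely many bihomogeneous elements, of degrees $(a,b)$ with $b>0$. Choose $N$ with $a+Nb>0$ for all these generators and all $s$.

The generators then have positive weight and vanish at fixed points. So $\pi$ embeds the fixed locus of $Y$ as a closed subset of the fixed locus of $M$, which is proper. For $y\in Y$, the limit of $t\pi(y)$ lies in some $M_s$. As $M_s$ is open and invariant, $y\in Y_s$. The functions in $\cO(M_s)$ have limits along $ty$, and the generators tend to zero. Hence $\lim_{t\to0}ty$ exists in $Y_s$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:geom}]
Let $Q\cup P$ have the arrows of both quivers. Put $\tilde Q=(Q\cup P)(\al)$ and fix a deformation $Z'$. For $I\subset S$ with $Z(I)\in l$, let $X(I)$ be the moduli space of $Z'$-stable abelian representations of $\tilde Q|_I$ whose restriction to $Q(\al)$ is $Z$-semistable. Lemma \ref{lm:contract}, applied to $Q(\al)\subset\tilde Q$, shows that $X=X(S)$ has pure cohomology.

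Let $Z(J)\in l$. Consider all abelian representations $M$ of $\tilde Q|_J$ whose restriction to $Q(\al)$ is $Z$-semistable. Their stack has virtual motive $q^{\oh p(J,J)}f_Z(J)$, since the arrows of $P$ are unrestricted. Such an $M$ is itself $Z$-semistable. By \eqref{eq:refine}, its HN type for $Z'$ is some $(I_1,\dots,I_s)\in\Pi(J)$. The steps of the filtration restrict to subrepresentations with $\theta=0$, so the factors restrict to objects of $\cA_l$ and define points of $X(I_k)$. Conversely, every extension of such factors has semistable restriction.

The extension data form an affine space of dimension $\sum_{j<k}(r+p)(I_k,I_j)$. This equals $\oh\sum_{j\ne k}(r+p)(I_j,I_k)$, because $r+p$ is symmetric on $\Lambda_l$. The quotient maps to the $X(I_k)$ are torus bundles, hence Zariski locally trivial. We obtain
\[
q^{\oh p(J,J)}f_Z(J)=\sum_{\Pi(J)}\ \prod_k\frac{[X(I_k)]_\vir}{\gm}.
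\]
Comparison with \eqref{eq:cumulant} gives $g^p_Z(J)=[X(J)]_\vir$ by induction on $|J|$.
\end{proof}

\section{Indecomposable semistable representations}\label{sec:kac}
In this section $k=\bF_q$. Algebras are finite-dimensional over $k$, and subalgebras contain $1$. An algebra is \emph{\'etale} if it is a product of fields. We write $E^A$ for the centralizer of $A$ in $E$ and $\Nil(E)$ for the set of nilpotent elements. Put $\iota(E)=1$ if $E/\operatorname{rad}E=k$, and $\iota(E)=0$ otherwise. A representation $x$ is absolutely indecomposable exactly when $\iota(\End x)=1$, and then it has $(1-q^{-1})|\End x|$ automorphisms. Hence
\begin{equation}\label{eq:orbits}
a_Z(Q,\al)(q)=\frac{q-1}{q\,|\GL_\al(k)|}\sum_{x\in R_Z(Q,\al)(k)}\iota(\End x)\,|\End x|.
\end{equation}

\subsection{Detecting indecomposability}
For \'etale $A$ define the M\"obius function $\omega(A)$ by $\omega(k)=1$ and $\sum_{A'\subset A}\omega(A')=0$ for $A\ne k$.

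\begin{lemma}\label{lm:mobius}
For every algebra $E\ne0$,
\[
q\sum_{A\subset E\text{ \'etale}}\omega(A)\,|\Nil(E^A)|=\iota(E)\,|E|.
\]
\end{lemma}
\begin{proof}
We first show that $|\Nil(E)|=\sum_B|\Nil(E^B)|$, where $B$ runs over the maximal \'etale subalgebras. Let $J=\operatorname{rad}E$ and $E/J=\prod_j\operatorname{Mat}_{n_j}(\bF_{q_j})$. The maximal \'etale subalgebras of $E/J$ are self-centralizing and correspond to the rational maximal tori of its unit group. There are $\prod_jq_j^{n_j(n_j-1)}$ of them \cite{St}, and this is also $|\Nil(E/J)|$ \cite{FH}.

By the Wedderburn--Malcev theorem, each \'etale subalgebra of $E/J$ lifts to $E$, uniquely up to conjugation by $1+J$. So the maximal \'etale subalgebras of $E$ are the lifts of those of $E/J$. Such a lift $B$ has $|J|/|J^B|$ conjugates under $1+J$, and $\Nil(E^B)=J^B$. Thus $\sum_B|\Nil(E^B)|=|J|\,|\Nil(E/J)|=|\Nil(E)|$.

Apply this identity to $E^A$, whose maximal \'etale subalgebras are the $B$ containing $A$. We get
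\[
\sum_A\omega(A)|\Nil(E^A)|=\sum_B|\Nil(E^B)|\sum_{A\subset B}\omega(A).
\]
This vanishes unless $k$ is maximal \'etale, that is, unless $\iota(E)=1$. In that case it equals $|J|=|E|/q$.
\end{proof}

We include a short proof of Hua's polynomiality theorem, using his filtration.

\begin{lemma}[Hua \cite{Hua}]\label{lm:poly}
The function $a_Z(Q,\al)$ is a polynomial in $q$ over $\bQ$.
\end{lemma}
\begin{proof}
Put $\fg=\prod_i\operatorname{Mat}_{\al_i}(k)$ and let $l$ be the ray of $Z(\al)$. By \eqref{eq:orbits} and Lemma \ref{lm:mobius},
\[
a_Z(Q,\al)(q)=\frac{q-1}{|\GL_\al(k)|}\sum_{(A,n)}\omega(A)\,\#\{x\in R_Z(Q,\al)(k)\mid A\cup\{n\}\subset\End x\},
\]
where $A\subset\fg$ is \'etale and $n\in\Nil(\fg^A)$. Write $A=\prod_j\bF_{q^{d_j}}$. The conjugacy class of $(A,n)$ is given by the degrees $d_j$ and the Jordan types of $n$ on the corresponding summands. These data range over a set independent of $q$. For fixed data, $\omega(A)$ is constant and the size of the class is a rational function of $q$.

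A representation commuting with $A$ is a direct sum of representations over the fields $\bF_{q^{d_j}}$. Semistability is unaffected by field extension, so it lies in $\cA_l$ if and only if all summands do. It therefore suffices to count the representations $M\in\cA_l$ commuting with a given nilpotent $n$.

Put $K_j=(\ker n\cap\operatorname{im}n^{j-1})/(\ker n\cap\operatorname{im}n^j)$. If $M\in\cA_l$, then all $K_j\in\cA_l$. The converse holds because $M$ is an iterated extension of the $K_j$. The map $M\mapsto(K_j)_j$, from the space of representations commuting with $n$ to $\prod_jR(Q,\dim K_j)$, is linear. It is split by $(K_j)_j\mapsto\bigoplus_jK_j\otimes k[t]/(t^j)$. So the count is a fixed power of $q$ times a product of point counts of semistable loci, and these are polynomials \cite{Re1}.

Thus $a_Z(Q,\al)$ is a rational function with integer values at all prime powers, hence a polynomial.
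\end{proof}

\subsection{Generic orbits}
Assume from now on that the characteristic is large compared with $|\al|$. Put $W=\prod_iS_{\al_i}$ and $\nu=\sum_i\binom{\al_i}2$, and equip $\fg$ with the trace pairing. Let $\fh\subset\bA^S$ be the hyperplane where the coordinates sum to zero. Let $\fh^\circ\subset\fh$ be the open set where no proper nonempty partial sum vanishes and the coordinates belonging to each vertex of $Q$ are distinct. The group $W$ acts freely on $\fh^\circ$.

An element of $\fg$ is \emph{generic} if its eigenvalues form a point of $\fh^\circ$. It has \emph{type} $w\in W$ if Frobenius permutes them by $w$. For each $w$ we can choose a generic $\GL_\al(k)$-orbit $\cO_w\subset\fg$ of type $w$. Indeed, the $w$-twisted form of $\fh$ is a vector space, and for large $q$ the excluded hyperplanes do not cover it.

\begin{proposition}\label{pr:fourier}
For every subalgebra $E\subset\fg$,
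\[
\frac1{|W|}\sum_{w\in W}\sgn(w)\,|\cO_w\cap E^\perp|=q^\nu\iota(E).
\]
\end{proposition}
\begin{proof}
Let $A\subset\ft\subset\fg$ with $\ft$ maximal \'etale. For $n\in\Nil(\fg^A)$ put
\[
G_{A,\ft}(n)=\frac{|\ft^\times|}{|(\fg^A)^\times|}\,Q^{(\fg^A)^\times}_{\ft^\times}(1+n),
\]
where the last factor is the Green function. We use two standard formulas. The expansion of the trivial character in Deligne--Lusztig characters \cite[Corollary 7.14]{DL} gives
\begin{equation}\label{eq:green}
\sum_{\ft\supset A}G_{A,\ft}(n)=1.
\end{equation}
Next, let $\psi$ be a nontrivial additive character of $k$, and let $f=s+n$ be a Jordan decomposition in $\fg$. The formula of Springer and Kazhdan \cite{Spr,Kaz} (see also \cite[\S7.3]{Let}) reads
\[
\sum_{\eta\in\cO_w}\psi(\tr\eta f)=\sgn(w)\,q^\nu\sum_{\eta\in\cO_w\cap\fg^s}\psi(\tr\eta s)\,G_{k[s],\fg^\eta}(n).
\]

Sum this over $f\in E$, noting that $s,n\in E$. The left side gives $|E|\,|\cO_w\cap E^\perp|$. On the right, group the terms according to $A=k[s]$. If $k\ne A\subset\fg^\eta$, then $A\otimes\bar k$ contains an idempotent $e\ne0,1$, and $\tr\eta e\ne0$ by genericity. So $\sum_{s\in A}\psi(\tr\eta s)$ is $q$ for $A=k$ and $0$ otherwise. By M\"obius inversion, the sum over those $s$ with $k[s]=A$ is $q\,\omega(A)$. Therefore
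\[
\sgn(w)\,|E|\,|\cO_w\cap E^\perp|=q^{\nu+1}\sum_{\eta\in\cO_w}\ \sum_{A\subset E\cap\fg^\eta}\omega(A)\sum_{n\in\Nil(E^A)}G_{A,\fg^\eta}(n).
\]
A maximal \'etale subalgebra of type $w$ is the centralizer of exactly $|C_W(w)|$ elements of $\cO_w$. So after averaging over $W$, every maximal \'etale $\ft\subset\fg$ occurs with weight one. By \eqref{eq:green} the average is $q^{\nu+1}\sum_{A\subset E}\omega(A)|\Nil(E^A)|$, and Lemma \ref{lm:mobius} completes the proof.
\end{proof}

\subsection{The semistable Kac conjecture}\label{sec:kacproof}
For $x\in R(Q,\al)$ and $y\in R(Q^\op,\al)$ let $\mu(x,y)=\sum_a[x_a,y_a]$ be the moment map. Its trace on every subrepresentation of $(x,y)$ is zero. So $(x,y)$ is simple if $\mu(x,y)$ is generic. Define
\[
\cY=\{(x,y)\mid x\in R_Z(Q,\al),\ \mu(x,y)\text{ generic}\}/\GL_\al.
\]
This is open in the moduli space of simple representations of $Q\cup Q^\op$. The eigenvalues of $\mu$ define a morphism $\rho\colon\cY\to\fh^\circ/W$. Let $Y_\xi$ be a geometric fibre, and put $d=1-\chi(\al,\al)+\nu$.

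\begin{proposition}\label{pr:constant}
The morphism $\rho$ is smooth of relative dimension $2d$. The pullback of $R^i\rho_!\Ql$ to $\fh^\circ$ is geometrically constant and pure of weight $i$.
\end{proposition}
\begin{proof}
Form $\tilde Q$ from $Q\cup Q^\op$ by attaching a leg $i_1\to\dots\to i_{\al_i-1}\to i$ at each vertex $i$, and give $i_j$ the dimension $j$. Take $\theta'$ as in Section \ref{sec:geom} and positive on the new vertices. This is possible because $\theta$ vanishes there. The leg maps of a $\theta'$-stable representation are injective, since a kernel would be a destabilizing subrepresentation. So the legs amount to a complete flag at each vertex of $Q$.

Let $B\subset\GL_\al$ be the stabilizer of the standard flags, with Lie algebra $\fb$. The variety $X$ of Lemma \ref{lm:contract} is then the quotient of an open set $U\subset R_Z(Q,\al)\times R(Q^\op,\al)$ by a free action of $B/\Gm$. The set $U$ contains every simple pair $(x,y)$ with $x$ semistable. Indeed, a proper nonzero subrepresentation is then everything on $Q_0$, so its quotient is supported on the legs.

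Let $\cX\subset X$ be the closed subvariety where $\mu(x,y)\in\fb$, and let $\lambda\colon\cX\to\fh$ be the diagonal part of $\mu$. The image of the differential of $\mu$ is $\End(x,y)^\perp$. At a point of $U$ the algebra $\End(x,y)\cap\fb$ consists of scalars, by stability. Hence $\End(x,y)^\perp+\fb^\perp$ is the space $\fg_0$ of elements of trace zero, and $\mu\colon U\to\fg_0/\fb^\perp$ is smooth. Restricting to $\fh\subset\fg_0/\fb^\perp$ and dividing by $B/\Gm$, we see that $\lambda$ is smooth of relative dimension $2r(\al,\al)-2(\dim B-1)=2d$.

The action of Lemma \ref{lm:contract} preserves $\cX$ and is circle compact on it, and $\lambda$ has weight $N+1$. So Proposition \ref{pr:family} applies. Finally, an invariant flag of a regular semisimple matrix is the same as an ordering of its eigenvalues. Thus the restriction of $\lambda$ to $\fh^\circ$ is the base change of $\rho$ along the \'etale cover $\fh^\circ\to\fh^\circ/W$.
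\end{proof}

\begin{proof}[Proof of Theorem \ref{th:kac}]
Since $\fh^\circ$ is geometrically connected, Proposition \ref{pr:constant} shows that $R^i\rho_!\Ql$ is given by a representation of $W\times\operatorname{Gal}(\bar k/k)$ on $H^i=H^i_c(Y_\xi,\Ql)$. The eigenvalues of the Frobenius $\mathrm{Fr}$ on $H^i$ have absolute value $q^{i/2}$. Let $Y_w$ be the fibre over the rational point defined by $\cO_w$. Since $w$ is conjugate to $w^{-1}$, the trace formula gives $|Y_w(k)|=\sum_i(-1)^i\tr(w\,\mathrm{Fr},H^i)$.

For fixed $x$, the linear map $y\mapsto\mu(x,y)$ has image $(\End x)^\perp$. Its kernel therefore has $q^{-\chi(\al,\al)}|\End x|$ elements. By Lang's theorem for $\GL_\al/\Gm$,
\[
|Y_w(k)|=\frac{q-1}{|\GL_\al(k)|}\sum_{x\in R_Z(Q,\al)(k)}q^{-\chi(\al,\al)}\,|\End x|\,|\cO_w\cap(\End x)^\perp|.
\]
Multiply by $\sgn(w)$ and average over $W$. Proposition \ref{pr:fourier} and \eqref{eq:orbits} turn the right side into $q^da_Z(Q,\al)(q)$. The same holds over every finite extension of $k$, so
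\[
q^{nd}a_Z(Q,\al)(q^n)=\sum_i(-1)^i\tr(\mathrm{Fr}^n,H^i_{\sgn})\qquad\text{for all }n\ge1.
\]
By Lemma \ref{lm:poly} the left side is a Laurent polynomial in $q^n$. The functions $n\mapsto z^n$ for distinct $z\ne0$ are linearly independent, and eigenvalues from different degrees have different absolute values. Hence $H^i_{\sgn}=0$ for odd $i$, and $\dim H^{2j}_{\sgn}$ is the coefficient of $q^{j-d}$ in $a_Z(Q,\al)$.

For the last assertion, $\cY$ is open in the corresponding variety $\cY_0$ for $Z_0$. The inclusion induces a $W$-equivariant map $H^i_c(Y_\xi)\to H^i_c(Y_{0,\xi})$. Its kernel is a quotient of $H^{i-1}_c(Y_{0,\xi}\setminus Y_\xi)$, which has weights at most $i-1$ by \cite[3.3.1]{Del}. Since $H^i$ is pure of weight $i$, the map is injective. Now take sign components.
\end{proof}

\section{MPS wall-crossing in arbitrary rank}\label{sec:wc}
Let $\Ga=\bZ^n$ carry an integral skew-symmetric form, put $\Ga_+^*=\bN^n\setminus\{0\}$, and let $Z^+$ and $Z^-$ be any two stability functions. For each ray $l$ and each sign, choose an integral bilinear form $p^\pm_l$ on $\Ga$ such that
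\[
p^\pm_l(\be,\ga)-p^\pm_l(\ga,\be)=\ang{\be,\ga}\qquad\text{whenever }Z^\pm(\be),Z^\pm(\ga)\in l.
\]
For a generic stability function one can take all these forms to be zero. Given two families of invariants $\bar\Omega^\pm_\ga$, $\ga\in\Ga_+^*$, in a commutative $\bQ(q^{\oh})$-algebra, the KS formula is
\begin{equation}\label{eq:KS}
\prod_l^\curvearrowright A^+_l=\prod_l^\curvearrowright A^-_l,\qquad
A^\pm_l=T_{p^\pm_l}^{-1}\exp\bigg(\frac1\gm\sum_{Z^\pm(\ga)\in l}\bar\Omega^\pm_\ga x^\ga\bigg).
\end{equation}

Define a signed quiver $Q$ with vertex set $\Ga_+^*$ by
\[
r(\be,\ga)=\begin{cases}
\ang{\ga,\be}&\text{if }\be<_{Z^-}\ga,\\
-p^-_l(\be,\ga)&\text{if }Z^-(\be),Z^-(\ga)\in l,\\
0&\text{if }\be>_{Z^-}\ga.
\end{cases}
\]
Its dimension vectors are the finitely supported maps $m\colon\Ga_+^*\to\bN$. Each involves only a finite subquiver, so the previous results apply. The map $m\mapsto\nn m=\sum m(\be)\be$ preserves the skew forms, and we pull back $Z^\pm$ and $p^\pm_l$ along it. Put $g(m)=g^{p^+_l}_{Z^+}(m)$, where $l$ is the ray of $Z^+(\nn m)$. The MPS formula is
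\begin{equation}\label{eq:MPS}
\bar\Omega^+_\ga=\sum_{\nn m=\ga}\frac{g(m)}{m!}\prod_\be(\bar\Omega^-_\be)^{m(\be)}\qquad\text{for all }\ga\in\Ga_+^*.
\end{equation}

\begin{proof}[Proof of Theorem \ref{th:wc}]
We first compute the series $F_{Z^-,l}$ of $Q$. No pair with nonzero multiplicity decreases the $Z^-$-phase. So the vertices of maximal phase destabilize every $G$ that contributes to \eqref{eq:f}, unless $Z^-$ maps the support of $m$ to a single ray $l$. In that case every $G$ is semistable, and $f_{Z^-}(m)=\gm^{-|m|}q^{-\oh p^-_l(m,m)}$. Writing $x_\be$ for the variable of the vertex $\be$, we get
\[
T_{p^-_l}F_{Z^-,l}=\exp\bigg(\frac1\gm\sum_{Z^-(\be)\in l}x_\be\bigg).
\]

The substitution $x^m\mapsto\prod_\be(\bar\Omega^-_\be)^{m(\be)}x^{\nn m}$ respects the commutative product, the product $\circ$ and the twists. It sends $F_{Z^-,l}$ to $A^-_l$. By \eqref{eq:g} it sends $F_{Z^+,l}$ to the series $A^+_l$ formed with the right side of \eqref{eq:MPS} in place of $\bar\Omega^+_\ga$. Lemma \ref{lm:HN} now shows that \eqref{eq:MPS} implies \eqref{eq:KS}. The converse follows because \eqref{eq:KS} determines $\bar\Omega^+$ from $\bar\Omega^-$, by induction on $|\ga|$. The description of the coefficients is Proposition \ref{pr:formula}.
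\end{proof}

If $r$ and $p^+_l$ are nonnegative on the support of $m$, then $g(m)$ is positive and geometric by Theorems \ref{th:pos} and \ref{th:geom}. This holds for all $m$ in the rank two setting of \cite{MR}. Some such condition is needed: crossing a rank two wall in the opposite direction changes the sign of the coefficient for two charges.

\end{document}
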